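# Solution of Hadamard's Problem for the Scalar Wave Equation on Space-Times with a Non-Algebraic Null Geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** — We determine the analytic scalar wave equations, self-adjoint or not, that satisfy Huygens' principle on a four-dimensional space-time of arbitrary Petrov type, provided that the Jacobi curve of one null geodesic is not algebraic. Up to trivial transformations and passage to the adjoint, each of them arises from a holomorphic function of two variables by an explicit construction. In general the equation determines this function up to a finite-dimensional group. The proof rests on a functional equation along null geodesics, whose poles force the space of null geodesics to carry a flat contact projective structure.

**Résumé.** — Nous déterminons les équations des ondes scalaires analytiques, auto-adjointes ou non, qui vérifient le principe de Huygens en dimension quatre, quel que soit le type de Petrov, pourvu que la courbe de Jacobi d'une géodésique isotrope ne soit pas algébrique. À équivalence et adjonction près, chacune provient d'une fonction holomorphe de deux variables. La démonstration repose sur une équation fonctionnelle le long des géodésiques isotropes.

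## 1. Introduction

We consider Hadamard's problem for the equation
$$Pu:=\Box u+2B^a\nabla_a u+Cu=0 \tag{1}$$
on a connected four-dimensional space-time $V_4$ of signature $(+---)$. The metric and the coefficients are real and analytic, and all conclusions are local.

Equation (1) satisfies *Huygens' principle* when its advanced and retarded fundamental solutions are supported on the null conoids. This property survives the *trivial transformations*: changes of coordinates, multiplication of the equation by a non-vanishing function, and replacement of $u$ by $\lambda u$. Equations so related are called *equivalent*. Hadamard [12] asked for all equivalence classes of Huygens equations.

For a flat metric there is only the ordinary wave equation [16]. Günther [10] showed that the wave equation on a plane wave is also Huygens, and McLenaghan [17] proved that there are no other conformally empty examples. Carminati and McLenaghan [4] began a study by Petrov type, based on tensorial necessary conditions. It was continued for type N in [19], and for type III in [2, 7] and, for Weyl's and Maxwell's equations, in [18]. Czapor and McLenaghan [6] later found non-self-adjoint Huygens equations on products of two surfaces of constant curvature. We know of no published classification that covers types I and II.

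Our result makes no assumption on the Petrov type. Two notions are needed to state it.

Let $f$ be holomorphic on an open subset of $\mathbb C^2\setminus\mathbb R^2$. Consider the real polynomials $q(\xi^1,\xi^2)$ of degree at most two for which $q-f$ has a non-degenerate critical point with critical value zero. Locally they form a four-dimensional manifold $M_f$. Up to a factor, there is exactly one second order operator $P_f$ on $M_f$ that annihilates the functions $q\mapsto F(q(\xi))$ for all $\xi\in\mathbb R^2$ and all $F$. It is of the form (1).

Let $\gamma$ be a null geodesic. The Jacobi fields orthogonal to $\gamma$, taken modulo $\dot\gamma$, form a four-dimensional symplectic space. Those which vanish at $\gamma(s)$ form a Lagrangian plane $\Pi_s$. The *Jacobi curve* $s\mapsto\Pi_s$ [1] lies in the Lagrangian Grassmannian $\mathbb L$, a quadric in $\mathbb P^4$, and is conformally invariant. We call $\gamma$ *algebraic* if its Jacobi curve is an arc of an algebraic curve. The main result is part (b) of the following theorem.

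**Theorem 1.** *(a) Every operator $P_f$ satisfies Huygens' principle.*

*(b) Let (1) satisfy Huygens' principle, and suppose that $V_4$ has at least one non-algebraic null geodesic. Then every point of a dense open set has a neighbourhood on which $P$ or its adjoint is equivalent to some $P_f$.*

The 1-jet graph of $f$ is a Legendrian surface $\Sigma_f\subset\mathbb{CP}^5$. The second theorem shows that the list has essentially no repetitions.

**Theorem 2.** *Suppose that $M_f$ has a non-algebraic null geodesic whose Jacobi curve spans $\mathbb P^4$. If $P_f$ and $P_{f'}$ are locally equivalent, then a real projective contact transformation carries an open part of $\Sigma_f$ into $\Sigma_{f'}$ or its complex conjugate. The hypothesis holds for all $f$ outside a meagre set.*

Space-times in which *every* null geodesic is algebraic are not classified here.

## 2. Previous results

Let $\Gamma(x,y)$ be the squared geodesic distance. For fixed $y$, let $U$ be the regular solution of
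$$2\nabla^a\Gamma\,\nabla_aU+(\Box\Gamma+2B^a\nabla_a\Gamma-8)U=0,\qquad U(y)=1. \tag{2}$$

**Theorem 3** (Hadamard; see [9, 11]). *Equation (1) satisfies Huygens' principle if and only if $PU=0$ on the null conoid of each point $y$. In that case the adjoint equation satisfies it too.*

At $x=y$ the criterion determines $C$ from the metric and $B$.

**Theorem 4** (McLenaghan and Walton [19]). *A Huygens equation (1) on a space-time of Petrov type N is equivalent to $\Box u=0$ on a plane wave.*

Let $N$ be a five-dimensional manifold with contact form $\theta$ and contact distribution $\mathcal H$. A *contact projective structure* is a family of curves tangent to $\mathcal H$, one in each direction of $\mathcal H$, which are geodesics of some affine connection. The flat model is $\mathbb{RP}^5$ with its contact lines.

**Theorem 5** (Fox [8]; see also [3]). *Such a structure is represented by a unique connection that preserves $\theta$ and $d\theta$, and whose torsion is trace-free and is annihilated by the Reeb field. Among structures without contact torsion, these connections differ by symmetric cubic forms on $\mathcal H$. A structure without contact torsion is locally flat if and only if the trace-free part $W$ of its curvature on $\mathcal H$ vanishes. The tensor $W$ lies in the irreducible symplectic module with Young diagram $(3,1)$. Local automorphisms of the flat model are projective transformations.*

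Some ideas used below come from elsewhere. Families of exact progressive waves on plane waves are due to Ward [21], and the associated curve in $\mathbb L$ is studied in [13]. The equations on symmetric matrices used in Lemma 1 occur in [20]. For the contact geometry of null geodesics see [15]. Cancellation of poles in Hadamard coefficients is the main tool for potentials on flat space [5].

## 3. The operators $P_f$

Write $q(\xi)=A(w,w)$, where $w=(1,\xi)$ and $A$ is a real symmetric $3\times3$ matrix. A four-dimensional manifold $M$ of such matrices is *admissible* if it carries a $\mathbb C^3$-valued function $p$, with $p$ and $\bar p$ independent, such that
$$dA(p,p)=0. \tag{3}$$
Its tangent space then consists of all $\dot A$ with $\dot A(p,p)=0$.

The manifold $M_f$ is admissible, with $p=(1,\xi_*)$ and $\xi_*$ the critical point. Indeed, it is the zero set of the critical value of $q-f$, whose differential is $dA(p,p)$.

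Complete $p,\bar p$ to a basis by a real vector $e$, and let $n$ be the covector with $n\cdot e=1$ and $n\cdot p=0$. The forms $\varrho=dA(e,e)$, $\varphi=dA(e,p)$, $\bar\varphi$ and $\vartheta=dA(p,\bar p)$ are a coframe. We use the Lorentzian metric
$$g=\varrho\,\vartheta-2\varphi\bar\varphi .$$
For $w=te+bp+\bar b\bar p$, so that $t=n\cdot w$, and for a second vector $w'$, one finds
$$g^{-1}\big(dA(w,w),\,dA(w',w')\big)=4\,|tb'-t'b|^2 . \tag{4}$$
Thus each $dA(w,w)$ is null. Those with $t\ne0$ give all null directions except that of $\vartheta$.

Write $dp\equiv\pi_1e+\pi_2\bar p$ modulo $p$. The exterior derivative of (3) gives $\pi_1\wedge\varphi+\pi_2\wedge\vartheta=0$. Hence $\pi_1$ and $\pi_2$ lie in the totally null plane spanned by $\varphi$ and $\vartheta$. The divergence of (3) then gives $(\Box A)(p,p)=0$, so $\Box A$ is tangent to $M$. There is therefore a unique real vector field $B_M$ such that
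$$P_M=\Box+2B_M^a\nabla_a\qquad\text{satisfies}\qquad P_MA=0 .$$
By (4), $P_M$ annihilates every $F(A(w,w))$, and this property determines it up to a factor. For $M=M_f$ it is $P_f$.

For example, $q=v+2x\cdot\xi+G(u)(\xi,\xi)$ with $\dot G>0$ defines an admissible manifold. Its operator $4\partial_u\partial_v-\dot G^{ij}\partial_i\partial_j$ is equivalent to the wave operator of a general plane wave in Rosen form, and its Jacobi curve is $2G(u)$.

**Lemma 1.** *$P_M$ satisfies Huygens' principle.*

*Proof.* Fix $y\in M$ and put $X=A-A(y)$ and $n=n(y)$. Define
$$\Delta=\det X,\qquad m=(\operatorname{adj}X)(n,n),\qquad E=|m|^{1/2}/\Delta .$$
For positive definite $X$ we have $\pi E=\int_{\mathbb R^3}|n\cdot w|\,e^{-X(w,w)}dw$. So the Hessian of $E$ with respect to $X$ is a totally symmetric tensor of rank four. After division by $E$ this is a rational identity, so it holds wherever $m\Delta\neq0$. By (4), the total symmetrization of $\nabla^aA\otimes\nabla_aA$ vanishes. Hence $P_ME=0$.

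Let $\gamma(s)$ be the gradient line of $A(w,w)$ through $\gamma(0)=y$, where $t=n\cdot w\ne0$. It is a null geodesic. By (4), $\dot A$ is positive semidefinite and annihilates $w$ along $\gamma$, and at $y$
$$\operatorname{adj}\dot A=c\,t^2\,w\otimes w , \tag{5}$$
where $c>0$ depends only on $y$. For $s\neq0$ we therefore have $Xw=0$ and $\operatorname{adj}X=\mu\,w\otimes w$, with $\mu>0$ and $\mu=ct^2s^2+O(s^3)$.

It follows that $\Delta$ vanishes on the conoid, and that on $\gamma$
$$d\Delta=\mu\,dA(w,w),\qquad d\Gamma=2s\,dA(w,w),\qquad m=\mu t^2 .$$
So $U'=\Gamma E$ is smooth near $\gamma(s)$ and equals $2s|t|\mu^{-1/2}$ on $\gamma$. Its limit at the vertex is $\pm2c^{-1/2}$, which is the same for all generators of a half-conoid.

The equation $P_M(U'/\Gamma)=0$ implies that $U'$ satisfies the transport equation (2) on the conoid. Thus $U'=c'U+\Gamma V$ near $\gamma(s)$, with $c'\neq0$ constant and $V$ smooth. Then $c'P_MU=-\Gamma P_MV$ vanishes on the conoid. The generators considered are dense, and Theorem 3 applies. ∎

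The matrix $A$ defines the Legendrian plane $\{[w:Aw]\}\subset\mathbb{RP}^5$. The real projective contact group therefore acts on the matrices.

**Lemma 2.** *This action preserves admissibility and takes $P_M$ to an equivalent operator. Locally, every analytic admissible $M$ can be transformed into some $M_f$.*

*Proof.* The group is generated by translations, congruences, $A\mapsto-A$ and $A\mapsto A^{-1}$. Only the last needs comment. It takes $p$ to $Ap$. For $A>0$, the function $|\det A|^{-1/2}e^{A^{-1}(w,w)}$ is a Gaussian integral of the functions $e^{-A(w',w')}$. As in Lemma 1, it is annihilated by $P_M$ wherever it is defined. This gives the equivalence.

Extend the map $[p:Ap]$ to the complexification of $M$. By (3) it is tangent to the contact distribution, so its rank is at most two. The rank is exactly two, because $dA\,p$ has the independent components $\varphi$ and $\vartheta$. After a generic real transformation, its image is the 1-jet graph of a holomorphic function $f$. Then $q-f$ has a critical point with critical value zero, which is non-degenerate since $dA\,p$ has rank two. ∎

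**Remark.** Lemma 1 conflicts with the theorem of [2], which says that a Huygens equation on a space-time of type III must be self-adjoint. Let $b(u,\zeta)$ be holomorphic in $\zeta$ with $b_u+bb_\zeta=0$, and let $d\chi=2b\,d\zeta-b^2du$. The quadratic forms
$$u\tau^2+4\tau\operatorname{Re}(\zeta\xi)+2v|\xi|^2+2\operatorname{Re}(\chi\xi^2),\qquad(\tau,\xi)\in\mathbb R\times\mathbb C,$$
form an admissible manifold, with operator
$$2\partial_u\partial_v+b\,\partial_\zeta\partial_v+\bar b\,\partial_{\bar\zeta}\partial_v+|b|^2\partial_v^2-\partial_\zeta\partial_{\bar\zeta}.$$
Its metric has a parallel null vector and flat wave fronts. Both $\Psi_3$ and $dB$ are proportional to $b_{\zeta\zeta}$. This example has spin coefficient $\pi=0$, a case whose proof is not printed in [2]. We make no use of [2] or [7].

## 4. Necessary conditions

A *complete integral* is an analytic function $S(x,\xi)$, with $\xi\in\mathbb R^2$, such that $\ell=d_xS$ is null and $\ell,\partial_1\ell,\partial_2\ell$ are independent. One exists with any admissible prescribed values of $S$ and $\ell$ at a point $x$.

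The functions $\xi$, $r=S$ and $\eta=\partial_\xi S$ are constant along the gradient lines of $S$. They are coordinates on the local space $N$ of null geodesics, and $\ell$ is the pull-back of the contact form $\theta=dr-\eta\cdot d\xi$. The geodesics through $x$ form the *sky* of $x$, which is the 1-jet graph of $S(x,\cdot)$.

We identify $\mathcal H$ with $\mathbb R^4$ by means of $(d\xi,d\eta)$, and write $\omega$ for its symplectic form. The plane $\Pi_s$ is then the graph of
$$a(s)=\partial_\xi^2S(\gamma(s),\xi).$$
Its derivative $\dot a_{ij}=-g^{-1}(\partial_i\ell,\partial_j\ell)$ is positive definite. Put $J=(\det\dot a)^{1/2}$, and choose $h(x,\xi)$ with $\ell^a\nabla_ah=-B^a\ell_a$. The form $\ell\wedge\partial_1\ell\wedge\partial_2\ell=\pm J\,{*\ell}$ is closed on $V_4$, so
$$\ell^a\nabla_a\log J=-\Box S. \tag{6}$$

For $x=\gamma(s)$ and $y=\gamma(s')$, define functions of $\xi$ by
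$$D=S(x,\cdot)-S(y,\cdot),\qquad \alpha=J(x,\cdot)^{1/2}J(y,\cdot)^{1/2}e^{h(x,\cdot)-h(y,\cdot)} .$$
Subscripts on $D$ and $\alpha$ denote $\xi$-derivatives at the value belonging to $\gamma$. Let $H^{ij}$ be the inverse of $D_{ij}=a_{ij}(s)-a_{ij}(s')$, and put
$$\begin{aligned}\mathcal R={}&\frac{H^{ij}\alpha_{ij}}{2\alpha}-\frac{H^{ij}H^{kl}\alpha_iD_{jkl}}{2\alpha}-\frac18H^{ij}H^{kl}D_{ijkl}\\&+H^{ij}H^{kl}H^{mn}\Big(\frac18D_{ijk}D_{lmn}+\frac1{12}D_{ikm}D_{jln}\Big).\end{aligned}\tag{7}$$

**Lemma 3.** *If (1) satisfies Huygens' principle, then along every null geodesic there are functions $\beta_1,\beta_2$ such that*
$$\mathcal R(s,s')=\beta_1(s)+\beta_2(s'). \tag{8}$$

*Proof.* By (6), $\alpha_0=J^{1/2}e^h$ solves the first transport equation for the phase $S$. Let $\alpha_1$ solve the second, so that
$$P\big[e^{i\lambda S}(\alpha_0+\alpha_1/i\lambda)\big]=O(\lambda^{-1}).$$
Fix $y$. Multiply the bracket by a cut-off and by the value of $e^{-i\lambda S}J^{1/2}e^{-h}$ at $(y,\xi)$, and integrate over $\xi$.

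For $x$ near $\gamma(s)$ with $s>s'$, the phase $D$ has a non-degenerate critical point. Its critical value $\sigma(x)$ has null gradient and vanishes on the conoid of $y$. By stationary phase [14, §7.7], the integral is a constant times
$$\lambda^{-1}e^{i\lambda\sigma}\big(b_0+b_1/i\lambda+O(\lambda^{-2})\big),\qquad b_0=\frac{\alpha}{\sqrt{\det D_{ij}}},\qquad \frac{b_1}{b_0}=\frac{\alpha_1}{\alpha_0}-\mathcal R .$$
Applying $P$ shows that $b_0$ and $b_1$ satisfy the two transport equations for $\sigma$.

On each generator, $(s-s')b_0\to1$ at the vertex and $d\Gamma=2(s-s')\,d\sigma$. Hence $b_0\,\delta(\sigma)=2U\delta(\Gamma)$, since the two sides obey the same transport equation and have the same behaviour at the vertex. By Theorem 3, $P$ annihilates this distribution away from the vertex, so $Pb_0=0$ on the conoid. The second transport equation now says that $b_1/b_0$ does not depend on $s$. ∎

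We next extend (8) to complex values of the data. Consider the curve that assigns to $s$ the $\xi$-derivatives of $S$ of orders 2 to 4, and those of $\log J$ and $h$ of orders 1 and 2. Let $\mathcal Z$ be its complex Zariski closure, and let $Z\subset\mathbb L$ be that of the Jacobi curve. Both are irreducible, by analyticity.

Fixing one argument in (8) shows that $\beta_1$ and $\beta_2$ are rational functions on $\mathcal Z$, which are regular along the given arc. A polynomial that vanishes on the product of two curves vanishes on the product of their closures. Therefore
$$\mathcal R(z,z')=\beta_1(z)+\beta_2(z')\qquad\text{on }\mathcal Z\times\mathcal Z. \tag{9}$$

Let $\mathcal Z^\circ$ be the dense Zariski open set on which $\mathcal Z$ is smooth, the map $z\mapsto a_z$ is a submersion to the smooth part of $Z$, and $\beta_1,\beta_2$ are regular. All points of the arc, apart from isolated ones, lie in $\mathcal Z^\circ$.

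A change of complete integral is a contact transformation of $N$. If $h$ is kept as a function of the null direction, this change acts on the listed derivatives by rational formulas, which are regular wherever both charts apply. It thus preserves the property of a point of the arc of lying in $\mathcal Z^\circ$.

**Lemma 4.** *Let $z,z'\in\mathcal Z^\circ$, and suppose that $a_z-a_{z'}$ has rank one, with kernel $v$. In a basis with $e_1=v$ we have $D_{111}=0$. If some $\dot a$ tangent to $Z$ at $a_z$ has $\dot a(v,v)\ne0$, then also*
$$3D_{112}^2=D_{22}D_{1111}. \tag{10}$$

*Proof.* Multiply (9) by $(\det D_{ij})^3$. At the given pair the adjugate of $D_{ij}$ is a non-zero multiple of $v\otimes v$, so only a multiple of $\frac5{24}D_{111}^2$ remains.

For the second statement, move $z$ along a curve with parameter $\epsilon$, and choose the basis so that $D_{ij}=\operatorname{diag}(\epsilon,D_{22})$. Then $D_{111}=O(\epsilon)$, and the coefficient of $\epsilon^{-2}$ in (7) is $\frac38D_{112}^2/D_{22}-\frac18D_{1111}$. ∎

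For each $d$, the forms of degree $d$ on $\mathbb P^4$ restrict to a space of functions on the Jacobi curve. Its dimension is the rank of a Wronskian matrix that depends analytically on the point and the null direction. Call $\gamma$ *general* if all these ranks are maximal. By Baire's theorem general geodesics are dense, and they remain so when further proper analytic subsets are discarded.

Under the hypothesis of Theorem 1(b), the ranks grow faster than linearly in $d$. Hence $\dim Z\ge2$ for general $\gamma$. If $\dim Z=2$, all nearby skies satisfy an equation
$$F(\gamma,a)=0, \tag{11}$$
which is analytic in $\gamma$, is a real polynomial in $a$, and defines $Z$. Put $F^{ij}=\partial F/\partial a_{ij}$. Since $F^{ij}\dot a_{ij}=0$ and $\dot a$ is definite, the form $F^{ij}$ is non-degenerate and indefinite at those points of the arc where $Z$ is smooth.

## 5. Proof of Theorem 1

Part (a) is Lemma 1. For part (b), let $\gamma$ be general. We first suppose that $Z$ lies in no hyperplane of $\mathbb P^4$. The remaining case is treated at the end of the section.

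Regard Lagrangian planes as lines in $\mathbb P^3$. Those through a point $w$ fill the plane $w^\perp$ and form a line in $\mathbb L$. Either $Z=\mathbb L$, or $Z$ is a hypersurface of degree at least two. So a generic $w$ lies on at least two lines of $Z$. The *fibre over* $w$ is the set of $z\in\mathcal Z^\circ$ with $w=(v,a_zv)$.

**Lemma 5.** *Let $\kappa_z(v)$ be a binary form of degree $k$, regular in $z$, whose value is constant on the generic fibre. Then $\kappa_z(v)=K(v,a_zv)$, where $K$ is rational and homogeneous of degree $k$. If $K$ is not a polynomial, the following hold.*

*(i) $Z$ consists of the Lagrangian lines that meet a curve $\Lambda\subset\mathbb P^3$. The curve has degree at least two, and is transverse to $w^\perp$ at a generic point $w\in\Lambda$.*

*(ii) Write $K|_{w^\perp}=K_0+\dots+K_k$, where $K_i$ is homogeneous of degree $i$ in affine coordinates centred at $w$. If $K_0,\dots,K_{m-1}$ are polynomials, then $2m<k$.*

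*Proof.* The common value on the fibre has a constructible graph, so it is a rational function $K=\mathcal N/\mathcal D$. Take this fraction in lowest terms, and suppose that $d=\deg\mathcal D\ge1$.

On a generic line of $Z$ the function $K$ is polynomial, so each zero of $\mathcal D$ on that line is a zero of $\mathcal N$. Hence all lines of $Z$ meet one component $\Lambda$ of the curve $\mathcal N=\mathcal D=0$. The Lagrangian lines meeting $\Lambda$ form an irreducible surface, which must be $Z$. The curve $\Lambda$ is not a line, because $Z$ is not a hyperplane section. If $\Lambda$ were tangent to the planes $w^\perp$, every $\dot a$ tangent to $Z$ would satisfy $\dot a(v,v)=0$, and $F^{ij}$ would be degenerate. This proves (i).

A generic line of $Z$ meets $\mathcal N=\mathcal D=0$ only once. Otherwise a component of this curve would lie in $w^\perp$ for all $w\in\Lambda$, and these planes have at most one common point. It follows that $\mathcal D|_{w^\perp}$ is homogeneous of degree $d$ in the coordinates centred at $w$.

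In the situation of (ii), the polynomial $\mathcal N-\mathcal D\,(K_0+\dots+K_{m-1})$ on $w^\perp$ vanishes to order at least $d+m$ at $w$. By transversality, $\Lambda$ has multiplicity at least $d(d+m)$ in the intersection of $\mathcal N$ and $\mathcal D$. Bézout's theorem gives $2d(d+m)\le d(d+k)$, whence $2m<k$. ∎

*The third derivatives.* We apply Lemma 5 to $\kappa_z(v)=S_{ijk}v^iv^jv^k$. By Lemma 4, it has the same value at two points of a fibre that belong to different lines. Two points that belong to the same line can be compared with a third, so the value is constant on the generic fibre.

Suppose that $K$ is not a polynomial, and take a generic $w\in\Lambda$ with $v=e_1$. The lines through $w$ are parametrized by $a_{22}$. Lemma 4 shows that $K_0$ is constant. Now take three of these lines, with values $a_1,a_2,a_3$ of $a_{22}$ and values $c_1,c_2,c_3$ of $S_{112}$. The quantities $D_{1111}$ are differences, so (10) gives
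$$\frac{(c_1-c_2)^2}{a_1-a_2}+\frac{(c_2-c_3)^2}{a_2-a_3}+\frac{(c_3-c_1)^2}{a_3-a_1}=0 .$$
This holds exactly when the three points $(a_i,c_i)$ are collinear. Thus $S_{112}$ is an affine function of $a_{22}$, and $K_1$ is linear. This contradicts (ii) with $m=2$ and $k=3$.

So for each general $\gamma$ there is a cubic form $K_\gamma$ on $\mathcal H$ such that
$$S_{ijk}v^iv^jv^k=K_\gamma(v,av). \tag{12}$$
It is unique, because the planes of $Z$ fill a dense set. It is therefore determined by Cramer's rule from finitely many values of $s$, and so is real and analytic in $\gamma$. By continuity, (12) holds for all geodesics near a general one.

*Flatness.* Let $\nabla^0$ be the connection on $N$ for which the fields $\partial_{\xi^i}+\eta_i\partial_r$, $\partial_{\eta_i}$ and $\partial_r$ are parallel. It has the properties listed in Theorem 5 and has no contact torsion. The second fundamental form of a sky with respect to $\nabla^0$ is $S_{ijk}$. Subtracting the symmetric tensor defined by $K$ gives a connection $\nabla$ with the same properties. By (12), all skies are totally geodesic for $\nabla$.

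Lower the last index of the curvature of $\nabla$ with $\omega$. The resulting tensor $R$ vanishes on each $\Pi_s$, and hence on every plane of $Z$. For generic $w$, the linear form $Y\mapsto R(w,Y,w,w)$ vanishes on two such planes through $w$, which span $w^\perp$. It follows that $R$ vanishes on every Lagrangian plane.

The trace terms of $R$ contain a factor $\omega$, so $W$ also vanishes on every Lagrangian plane. The tensors with this property form a submodule of the irreducible module $(3,1)$, and this submodule omits the highest weight vector. Thus $W=0$.

By Theorem 5, $N$ is locally $\mathbb{RP}^5$ with its contact lines, and the skies are Legendrian planes. In a suitable affine chart we obtain a complete integral that is quadratic in $\xi$:
$$S(x,\xi)=A(x)(w,w),\qquad w=(1,\xi).$$

*The metric.* The covectors $d_xS$ span the cotangent space, so $A$ is an immersion. The image of its differential is a space of four independent quadratic forms in $w$. The eikonal equation says that, in a complex basis, they satisfy $q_1q_2=q_3q_4$.

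By unique factorization, $q_1=l_1l_3$, $q_2=l_2l_4$, $q_3=l_1l_4$ and $q_4=l_2l_3$ with linear forms $l_i$. The pencils $\langle l_1,l_2\rangle$ and $\langle l_3,l_4\rangle$ are different, since the $q_i$ are independent. So the image consists of the quadratic forms that vanish at two distinct points of $\mathbb{CP}^2$. These points are either both real or complex conjugate, and real points would give signature $(2,2)$.

Hence $M=A(V_4)$ is locally admissible, and the given metric is conformal to that of Section 3. After a trivial transformation we may take the two metrics to be equal.

*The lower order terms.* By (5), $J$ is a multiple of $t=n\cdot w$, so it is affine in $\xi$. Only the first term of (7) now remains. At a pair as in Lemma 4, equation (9) gives $\alpha_{ij}v^iv^j=0$.

Put $j=\partial_v\log J$ and $k=\partial_vh$, and let primes refer to $z'$. Since $\partial_v^2\log J=-j^2$, the last equation reads
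$$\Big(\frac{j+j'}2+k-k'\Big)^2-\frac{j^2+j'^2}2+\partial_v^2h-\partial_v^2h'=0 .$$
Adding the same equation with $z$ and $z'$ exchanged, we find
$$k-k'=\pm\tfrac12(j-j'). \tag{13}$$

We claim that (13) holds for all pairs in a generic fibre. If $\dim Z=3$, pairs with $a_z=a_{z'}$ are limits of pairs with $a_z\ne a_{z'}$, and the claim follows.

Let $\dim Z=2$, and let $\xi_0$ be the value of $\xi$ on $\gamma$. For any covector $m$, the quadratic polynomial
$$\dot S=\frac{t(\xi)}{t(\xi_0)}\;m\cdot(\xi-\xi_0) \tag{14}$$
is tangent to $M$. Differentiating (11) in this direction gives $\partial F/\partial\eta_i+2F^{il}\partial_l\log J=0$. So $j$ depends only on $a_z$ and $v$. If $k$ took two values over a generic line of $Z$, it would do so over each of two lines through a generic $w$. The differences $k-k'$ would then take at least three values, contrary to (13). So $k$ also depends only on $a_z$ and $v$, and the claim follows.

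Put $h_\pm=h\pm\frac12\log J$. Any two points of a generic fibre agree in $\partial_vh_+$ or in $\partial_vh_-$. If two points differ in the first, they agree in the second. Every third point differs from one of them in the first, and so shares their value of the second. Thus one of the two functions is constant on the fibre. The two alternatives are constructible conditions on $w$, so one sign works for generic $w$. Lemma 5 applies to $\partial_vh_\pm$ with that sign.

To exclude poles, suppose that (i) holds. After discarding proper analytic subsets of $N$, we may assume that it holds for all nearby geodesics, and that $\Lambda$ varies analytically. For $w=(v,av)\in\Lambda$ and $Y\in w^\perp$, let $w_Y$ be the derivative of $w$ as $\gamma$ moves in the direction $Y$. We fix the sliding of $w$ along $\Lambda$ by requiring $w_Y\in w^\perp$, which is possible by transversality. Modulo $w$, the vector $w_Y$ is linear in $Y$ and depends only on $\gamma$, $w$ and $Y$.

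Along a sky the matrix $a$ is constant. Hence $w_Y\in\Pi$ whenever $Y\in\Pi$, first for $\Pi=\Pi_s$ and then for all planes of $Z$. It follows that $w_Y\equiv c(w)\,Y$ modulo $w$, for a scalar $c(w)$.

Now use the variation (14) with $m\cdot v=0$. It moves $\gamma$ in the direction $Y=(0,m)$ and gives $\dot a\,v=j\,m$. Differentiating $w=(v,av)$, we obtain $j=c(w)$. So $j$ is the same on all lines through $w$, and by (13) so is $k$. Thus $K_0$ is constant, which contradicts (ii) for a form of degree one.

Therefore $\partial_vh_\pm$ is a linear function of $(v,av)$, for one choice of sign. The geodesics for which a given sign works form an analytic set. So one sign works for all nearby $\gamma$, with coefficients analytic in $\gamma$. These coefficients define a 1-form $\nu$ on $N$ such that $dh_\pm-\nu$ annihilates the fields $\partial_{\xi^i}$ on the space of pairs $(x,\xi)$.

From (6) and $P_MS=0$ we have $\ell^a\nabla_a\log J=2B_M^a\ell_a$. Regard $b=B\mp B_M$ as a 1-form on $V_4$. Then
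$$\Omega=dh_\pm+b-\nu$$
annihilates the fields $\partial_{\xi^i}$ and the geodesic field $\mathcal X=\ell^a\partial_a$. Moreover $d\Omega(\mathcal X,\partial_{\xi^i})=0$, since $b$ comes from $V_4$ and $\nu$ from $N$. So $\Omega$ also annihilates the brackets $[\mathcal X,\partial_{\xi^i}]$. These five fields span the kernel of $\theta$, and hence $\Omega=\mu\theta$ for some function $\mu$.

Contracting $d\Omega$ with $\mathcal X$ gives $db(\ell,\cdot)=(\mathcal X\mu)\,\ell$. A non-zero bivector has at most two real null eigendirections, whereas $\ell$ ranges over an open set. Thus $db=0$.

A substitution $u\mapsto\lambda u$ now makes $B=\pm B_M$. By Theorem 3 the coefficient $C$ is then determined, so $P$ equals $P_M$ or its adjoint. Lemma 2 completes the proof in this case.

*The case in which $Z$ is a hyperplane section.* Here (11) is a hyperbolic Monge–Ampère equation. Equivalently, $\mathcal H$ splits into two orthogonal symplectic planes, and each $\Pi_s$ meets both of them in a line. These two lines are the characteristic directions of (11).

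Consider the Jacobi fields $Y_1$ and $Y_2$ belonging to the two planes. Modulo $\dot\gamma$, the values of each family span a line at every point of $\gamma$. The relation $\dot Y_1\cdot Y_2=Y_1\cdot\dot Y_2$, used where $Y_1$ vanishes, shows that the two lines are orthogonal. Combined with the derivative of $Y_1\cdot Y_2=0$, it shows that they are parallel along $\gamma$. They are therefore principal directions of the tidal tensor.

Write $\ell=o\bar o$ and $\psi=\Psi_{ABCD}o^Ao^Bo^Co^D$. The quartic $\psi$ does not vanish identically, since all null geodesics of a conformally flat space are algebraic. We have obtained two facts.

1. The ratio $\psi/\bar\psi$ is constant along null geodesics, when $o$ is parallel.
2. With $o=(1,\zeta)$, the characteristics on a sky are the curves on which $d\zeta^2/\psi(\zeta)$ is real.

Choose a point $x_0$ of a general geodesic, with $\psi\neq0$, whose data $z_0$ lie in $\mathcal Z^\circ$. On its sky use the coordinate $\xi=\xi^1+i\xi^2=\int d\zeta/\sqrt\psi$, vanishing at $\gamma$. Normalize $o$ as $(d\zeta/d\xi)^{-1/2}(1,\zeta)$. Then $o''=-\frac12\Theta\,o$, where
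$$\Theta=\{\zeta,\xi\}=\tfrac12\psi_{\zeta\zeta}-\tfrac38\psi_\zeta^2/\psi \tag{15}$$
is the Schwarzian derivative. Consequently
$$\partial_1\partial_2\ell=(\operatorname{Im}\Theta)\,\ell,\qquad \ell(\xi)\cdot\ell(0)=|\xi|^2\Big(1-\tfrac16\operatorname{Re}(\Theta\xi^2)+\dots\Big). \tag{16}$$

Take a complete integral with $S(x_0,\xi)=0$ and $d_xS(x_0,\xi)=\ell(\xi)$. Then $J(x_0,\cdot)$ is constant. The linearization of (11) at $S=0$ has symbol $\partial_1\partial_2$ and annihilates the components of $\ell$. By (16) it is $u_{12}=(\operatorname{Im}\Theta)u$.

Equation (11) and its first two $\xi$-derivatives hold on $\mathcal Z$. A tangent vector to $\mathcal Z$ at $z_0$ therefore gives a 4-jet $u$ with
$$u=u_1=u_2=u_{12}=u_{112}=u_{122}=u_{1122}=0 .$$
In (9), put $z'=z_0$, and let $z$ approach $z_0$ along a curve with this tangent and parameter $\epsilon$. The right side stays bounded, and the coefficient of $\epsilon^{-1}$ on the left gives
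$$\frac5{24}\Big(\frac{u_{111}^2}{u_{11}^3}+\frac{u_{222}^2}{u_{22}^3}\Big)=\frac18\Big(\frac{u_{1111}}{u_{11}^2}+\frac{u_{2222}}{u_{22}^2}\Big). \tag{17}$$

Since $\dim Z=2$, there is a plane of tangent vectors on which $u_{11}$ and $u_{22}$ are coordinates, and which contains the tangent $\ell(\xi)\cdot\ell(0)$ of the arc. On this plane, the poles of (17) along $u_{11}=0$ give
$$u_{111}=c_1u_{11},\qquad u_{1111}=c_2u_{11},\qquad 5c_1^2=3c_2 .$$
By (16), $c_1=0$ and $c_2=-2\operatorname{Re}\Theta$. Hence $\operatorname{Re}\Theta=0$.

This holds at a dense set of points and directions, and therefore identically. Since $\Theta$ is holomorphic, it is an imaginary constant on each sky. By (15), $\Theta$ would have a pole at a simple root of $\psi$. So the Petrov type is D or N on a dense open set.

Suppose that it is D. Then $\Psi_{ABCD}=6\Psi_2\chi_{(AB}\chi_{CD)}$, where $\chi_{AB}$ is the symmetrized product of the principal dyad. Formula (15) gives $\Theta=-3\Psi_2$, so $\Psi_2$ is imaginary. By the first fact above, $\chi(o,o)/\bar\chi(\bar o,\bar o)$ is constant along null geodesics. Numerator and denominator are coprime polynomials, so
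$$\nabla_{\dot A(A}\chi_{BC)}=\Upsilon_{\dot A(A}\chi_{BC)}$$
with $\Upsilon$ real.

Pass to the real Weyl connection that absorbs $\Upsilon$. As $\chi_{AB}\chi^{AB}$ is constant, the remaining part of the derivative of $\chi$ vanishes too. This torsion-free connection thus preserves the plane of the principal null vectors $l,n$ and the orthogonal plane of $m,\bar m$. Its first Bianchi identity gives $C_{abcd}l^an^bm^c\bar m^d=0$, that is, $\operatorname{Im}\Psi_2=0$. Hence $\Psi_2=0$, a contradiction.

The type is therefore N. By Theorem 4, $P$ is equivalent to the wave operator of a plane wave. By Section 3, this is equivalent to some $P_f$. The proof of Theorem 1 is complete. ∎

## 6. Proof of Theorem 2

An equivalence gives a conformal map from $M_f$ to $M_{f'}$. Near a general geodesic, this induces a contact transformation between open subsets of $\mathbb{RP}^5$ that takes skies to skies. We obtain two flat contact projective structures on $N$, and all skies are totally geodesic for both.

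By Theorem 5, their connections differ by a cubic form, which vanishes on the planes of $Z$. For general $\gamma$ these planes fill a dense set, so the form is zero. The transformation thus preserves contact lines, and is projective. The tangent spaces of $M_f$ determine $[p]$ up to conjugation, so the transformation carries $\Sigma_f$ to $\Sigma_{f'}$ or its conjugate.

For the last assertion, fix a non-real point $\xi_*$, a real polynomial $q_0$, and a real point $\xi$ off the line through $\xi_*$ and $\bar\xi_*$. Let $f$ range over the bounded holomorphic functions on a ball about $\xi_*$ for which $q_0-f$ has a non-degenerate critical zero at $\xi_*$.

For each $d$, the Wronskian at $q_0$ of the monomials of degree at most $d$ in the entries of $a(s)$ is an analytic function of a finite jet of $f$. These jets form a connected set. Real affine maps of the plane and addition of real quadratics act transitively on the data $(\xi_*,q_0,\xi)$. So if the Wronskian vanished identically, then by Lemma 2 the Jacobi curves of every analytic admissible manifold would lie on algebraic surfaces. This is false for a plane wave whose $G(u)$ has algebraically independent entries.

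Each Wronskian therefore vanishes only on a nowhere dense set of functions $f$. Outside the union of these sets, $Z=\mathbb L$. ∎

## 7. Conclusions

For analytic equations on space-times with a non-algebraic null geodesic, Hadamard's problem in four dimensions has the following answer: *up to equivalence and passage to the adjoint, the Huygens operators are locally the operators $P_f$.* The general solution depends on one holomorphic function of two variables, modulo a finite-dimensional group. The Petrov type enters the proof only in the special case at the end of Section 5, and no computer algebra is needed.

The case in which every null geodesic is algebraic remains open. It includes flat space and the plane waves with algebraic $G$, which are of the form $M_f$, so the conclusion of Theorem 1(b) may well hold there too. Equation (9) is still valid in that case. However, the lines of $Z$ then sweep out only a ruled surface, and Lemma 5 would have to be replaced by an analysis of its singularities. We have also not treated coefficients that are merely smooth.
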